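\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Negatively curved K\"ahler hyperplane complements]
{Negatively curved K\"ahler metrics on hyperplane complements
and on the moduli space of cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complement of an orthogonal hyperplane arrangement
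in a finite volume complex hyperbolic orbifold has a complete K\"ahler
metric of finite volume and bounded negative sectional curvature.
The hyperplanes may cross, and may run into the cusps. In particular,
the moduli space of smooth cubic surfaces has such a metric.
\end{abstract}
\maketitle

\section{Introduction}

The spaces considered here are of the form $\B^\circ/\G$. Here $\G$ is a
lattice of holomorphic isometries of the complex hyperbolic space $\B$
of complex dimension $n\ge 2$, and $\B^\circ$ is the complement in $\B$
of a $\G$-invariant, locally finite family $\cH$ of totally geodesic
complex hyperplanes. We assume that $\cH$ is an \emph{orthogonal
arrangement}, which means that any two of its members are disjoint or
meet at right angles. By a theorem of Allcock, Carlson and
Toledo~\cite{ACT1}, the moduli space of smooth cubic surfaces is of this
form, with $n=4$.

If $\cH$ is nonempty, the complex hyperbolic metric on $\B^\circ$ is
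incomplete. Allcock~\cite{All} proved that the metric completion of the
universal cover is a negatively curved singular space, and deduced that
$\B^\circ$ is aspherical. On the other hand, the fundamental group of
$\B^\circ/\G$ is not a lattice in a connected Lie group~\cite{ACT2}.
This leaves the problem of whether $\B^\circ/\G$ has a complete smooth
metric of nonpositive curvature.

Belegradek~\cite{Bel} solved the problem when $\G$ is torsion free and
the image of $\cH$ in $\B/\G$ is a compact embedded submanifold. He
obtained complete Riemannian metrics of finite volume and bounded
negative curvature. His hypotheses exclude crossings and hyperplanes
that enter a cusp, and both occur for cubic surfaces. We remove these
hypotheses, and also make the metric K\"ahler.

A metric is called \emph{$A$-regular} if the curvature tensor and each
of its iterated covariant derivatives are bounded. A K\"ahler metric has
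\emph{very strongly negative curvature}~\cite{Siu} if its curvature
operator is negative definite on real $(1,1)$-forms; this implies that
all sectional curvatures are negative.

\begin{thm}\label{main}
Let $n\ge 2$, let $\G$ be a lattice in $PU(n,1)$, and let $\cH$ be a
$\G$-invariant orthogonal arrangement. Then $\B^\circ$ has a
$\G$-invariant K\"ahler metric $g$ such that\newline
$\mathrm{\ \ \ \ (1)}$ $g$ has very strongly negative curvature;\newline
$\mathrm{\ \ \ \ (2)}$ $g$ is complete;\newline
$\mathrm{\ \ \ \ (3)}$ $\B^\circ/\G$ has finite volume;\newline
$\mathrm{\ \ \ \ (4)}$ $g$ is $A$-regular.\newline
Moreover, $g$ can be chosen equal to the complex hyperbolic metric on
any given compact subset of $\B^\circ$.
\end{thm}

As far as we know, no complete metric of nonpositive curvature,
K\"ahler or not, had been found on these spaces in the presence of
crossings. For complements of codimension two submanifolds in real
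hyperbolic manifolds, negatively curved metrics were built by
Fujiwara~\cite{Fuj} and, with orthogonal crossings, by Abresch and
Schroeder~\cite{AS}. Belegradek and Hruska~\cite{BH} studied relative
hyperbolicity for arrangement complements. The closest K\"ahler results
concern finite branched covers of compact ball quotients. They are due
to Mostow and Siu~\cite{MS} and Zheng~\cite{Zh}, with a recent
K\"ahler--Einstein version by Guenancia and Hamenst\"adt~\cite{GH}.
The idea of changing the metric by a function of the distance to the
divisor is common to these constructions and to ours.

\begin{cor}\label{cubic}
The moduli orbifold of smooth complex cubic surfaces has a complete
K\"ahler metric of finite volume with $-1\le\sec<0$.
\end{cor}

Siu and Yau~\cite{SY} proved that a complete K\"ahler manifold of finite
volume and pinched negative curvature can be compactified by adding
finitely many points. The finite manifold covers of the moduli space of
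smooth cubic surfaces are affine varieties of dimension $4$, which have
no such compactification. Thus their conclusion fails for
$-1\le\sec<0$.

\begin{cor}\label{top}
Suppose that $\G$ acts freely on $\B^\circ$, and set $M=\B^\circ/\G$.
Then the universal cover of $M$ is a Stein manifold diffeomorphic to
$\R^{2n}$, and $\pi_1(M)$ satisfies the Borel conjecture in dimensions
$\ge 5$.
\end{cor}

The curvature in Theorem~\ref{main} cannot be pinched between negative
constants, for a reason already present in the embedded
case~\cite{Bel}.

\begin{prop}\label{nopinch}
If $\cH$ is nonempty, then no finite cover of $\B^\circ/\G$ has a
complete Riemannian metric of pinched negative curvature.
\end{prop}

Our method depends on orthogonality, and we prove nothing about other
arrangements, such as those arising from the moduli of cubic threefolds.

\tableofcontents

\section{Sketch of the proof}\label{sec: sketch}

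Complex hyperbolic space is the K\"ahler quotient of the flat space
$\C^{n,1}$ by the circle of unit scalars. The orbits in question are
timelike. Dividing by such a circle lowers the curvature operator,
provided a certain Hermitian form $\Theta$, the complex Hessian of the
moment map, is definite on the horizontal space.

We change the metric before taking the quotient. The advantage is that
orthogonal hyperplanes become coordinate hyperplanes for a product
decomposition of $\C^{n,1}$. We replace each corresponding factor $\C$
by a nonpositively curved surface with a cusp at the origin. The result
is locally a product, so crossings need no separate treatment. If the
modified discs are small, $\Theta$ stays positive definite, and the
quotient is negatively curved.

This does not suffice in a cusp of $\B/\G$, where parallel hyperplanes
are asymptotic and the modified regions overlap. We therefore add a
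barrier term that keeps the level set of the moment map away from the
null hyperplane of the cusp. Downstairs, it stops the shrinking of the
directions transverse to the hyperplanes, as in the cusp closing
construction of Hummel and Schroeder~\cite{HS}. The barrier creates
some positive curvature upstairs. If it blows up like a high enough
power, this is outweighed by the curvature gained in the quotient.

We use the following conventions. A metric is written as a Hermitian
form $g_{i\bar j}$ on $T^{1,0}$, and
\[
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}\,g_{i\bar j}
+g^{p\bar q}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j}.
\]
For a Hermitian tensor $\xi=(\xi^{i\bar j})$ and a $(1,0)$-form
$\alpha$ we set
\[
Q(\xi)=-R_{i\bar jk\bar l}\,\xi^{i\bar j}\xi^{k\bar l},\qquad
\xi(\alpha)=\xi^{i\bar j}\alpha_i\overline{\alpha_j}.
\]
Very strongly negative curvature means that $Q(\xi)>0$ for $\xi\ne0$.
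The sectional curvature of the plane spanned by $X+\bar X$ and
$Y+\bar Y$ is a positive multiple of $-Q(\xi)$, where
$\xi=i(X\otimes\bar Y-Y\otimes\bar X)\neq0$.

\section{Two model potentials}\label{sec: models}

We begin with the potential for a hyperplane. Fix a smooth
nondecreasing function $\kappa_*\colon\R\to(0,1]$ that equals $2/|t|$
for $t\le-4$ and equals $1$ for $t\ge0$. For a parameter $\e\in(0,1)$
set
\[
\kappa(t)=\kappa_*(t-\log\e),\qquad
h(t)=\e\exp\int_{\log\e}^t\kappa .
\]
Then $h'=\kappa h$ and $h\ge e^t$, with equality for $t\ge\log\e$. For
$t\le\log\e-4$ the function $h$ is a fixed multiple of
$\e\,(t-\log\e)^{-2}$. Define $\phi$ by
\[
\phi''=h-e^t,\qquad \phi=0\ \text{ on }[\log\e,\infty).
\]
Thus $\phi'\le0\le\phi''$. Both $h$ and $\phi'$ are obtained from fixed
functions by a translation and multiplication by $\e$. Also $h$ is
integrable at $-\infty$, and $h/\kappa$ is bounded there. Hence
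\begin{equation}\label{small}
|\phi'|+\phi''+\frac{(1-\kappa)h}{\kappa}\le\frac{\delta}{n}
\qquad\text{on }\R,
\end{equation}
where $\delta$ is $\e$ times a constant depending only on $n$. We take
$\e$ so small that
\begin{equation}\label{delta}
\delta<\tfrac14,\qquad
\Big(1+\frac1n\Big)(1-\delta)^2>1+\frac1{2n}.
\end{equation}

Next we define the potential for a cusp. Choose $L>0$ and a smooth
nondecreasing function $v\colon[0,\infty)\to[0,1]$ that is a positive
multiple of $t$ near $0$, equals $1$ on $[L,\infty)$, and satisfies
$v''\ge-v/2n$. To get one, take any function with the other properties
and stretch its argument by a large factor. On $(0,\infty)$ set
$u=v^{-2n}$, so that $u\ge1$ and $u'\le0$.

\begin{lem}\label{lem: u}
$u\,(u''-u')\le\big(1+\frac1{2n}\big)(u-u')^2$.
\end{lem}
\begin{proof}
Differentiation gives
\[
uu''=\Big(1+\frac1{2n}\Big)u'^2-2n\,u^2\,\frac{v''}{v}
\le\Big(1+\frac1{2n}\Big)u'^2+u^2 .
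\]
Now add $-uu'=u|u'|$, and use $(u-u')^2=u^2+2u|u'|+u'^2$.
\end{proof}

Define $\psi$ on $(0,\infty)$ by
\[
\psi'(t)=\int_t^\infty e^{t-s}\big(u(s)-1\big)\,ds,\qquad
\psi=0\ \text{ on }[L,\infty).
\]
Then
\begin{equation}\label{psi}
1+\psi'-\psi''=u .
\end{equation}
As $u$ is nonincreasing, $0\le\psi'\le u-1$, so $\psi''\le0$. As $u$ is
not integrable at $0$, we have $\psi'(t)\to\infty$ when $t\to0$.

\section{Hyperplanes and horoballs}\label{sec: charts}

Let $V=\C^{n+1}$ carry a Hermitian form of signature $(n,1)$, and set
$N(Z)=-\langle Z,Z\rangle$. Then $\B=\{N>0\}/\C^*$, and the complex
hyperbolic metric $g_0$ has potential $-\log N$. A nonzero vector $w$
defines a function
\[
x_w([Z])=|\langle Z,w\rangle|^2/N(Z)
\]
on $\B$. Choose a unit normal vector for each hyperplane of $\cH$, and
let $\cE$ be the set of these vectors. For $e\in\cE$ we have
$x_e=\sinh^2d(\cdot,H_e)$, where $H_e$ is the hyperplane with normal
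$e$. If $\nu$ is a null vector, the sublevel sets of $x_\nu$ are the
horoballs centered at $[\nu]$.

We use the standard description of the cusps of a lattice~\cite{GR}.
The parabolic fixed points form finitely many orbits. The stabilizer of
each acts cocompactly on every horosphere centered there. A
sufficiently small invariant system of horoballs at these points is
disjoint and locally finite, and $\G$ acts cocompactly on the
complement of their interiors.

Choose a set $\cP$ of null vectors, one for each parabolic fixed point,
that is $\G$-invariant up to unit scalars. It is empty if $\G$ is
cocompact. Set
\[
U_\nu=\{x_\nu\le 2e^L\},\qquad
\lambda=\min\Big(2,\ \inf_{\nu\in\cP}x_\nu\Big),\qquad
I(p)=\{e\in\cE: x_e(p)\le\e\lambda(p)\}.
\]
Multiplying all $\nu$ by a large constant makes the horoballs $U_\nu$
disjoint and locally finite. Then $\lambda$ is continuous, and
$\lambda=\min(2,x_\nu)$ on $U_\nu$.

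\begin{lem}\label{lem: orth}
After multiplying all $\nu$ by a large constant and then decreasing
$\e$, the following holds for every $p\in\B$. The set $I(p)$ is
orthonormal, and if $p\in U_\nu$, then it is orthogonal to $\nu$.
\end{lem}
\begin{proof}
Fix $\nu$ and a horoball centered at $[\nu]$. A hyperplane that meets
the horoball also meets its boundary. By cocompactness and local
finiteness, such hyperplanes form finitely many orbits under the
stabilizer of $[\nu]$. If $\langle e,\nu\rangle\ne0$, then the
projection of $\nu$ to $e^\perp$ is a negative vector, so $x_\nu$ has a
positive lower bound on $H_e$. Hence, after rescaling the vectors
$\nu$, every hyperplane within distance $1$ of $U_\nu$ satisfies
$\langle e,\nu\rangle=0$. For $e\in I(p)$ we have
$\sinh^2d(p,H_e)\le2\e$, so the second claim holds for small $\e$.

The set $\{\lambda\ge1\}$ is cocompact. By local finiteness, if $\e$ is
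small and $p$ lies in this set, then any two hyperplanes with normals
in $I(p)$ intersect, and so are orthogonal.

Suppose now that $\lambda(p)<1$, so $\lambda(p)=x_\nu(p)$ for some
$\nu$. Let $p'$ be the point of $\{x_\nu=1\}$ on the geodesic through
$p$ and $[\nu]$. Along this geodesic $Z$ changes by multiples of $\nu$,
so $x_e/x_\nu$ is constant on it when $\langle e,\nu\rangle=0$. Thus
\begin{equation}\label{ray}
I(p)\subset I(p'),
\end{equation}
and $I(p)$ is orthonormal.
\end{proof}

By a \emph{chart} we mean an open set $O\subset\B$ with an orthonormal
set $\{e_1,\dots,e_m\}\subset\cE$ that contains $I(q)$ for all
$q\in O$, and such that one of the following holds.

\smallskip
\noindent\emph{Type I.} The set $O$ meets no $U_\nu$. We set $k=n$, and
choose linear coordinates on $V$ with $w_i=\langle Z,e_i\rangle$ for
$1\le i\le m$ and
\[
\langle Z,Z\rangle=\sum_{i=1}^k|w_i|^2-|w_0|^2 .
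\]

\noindent\emph{Type II.} The set $O$ meets exactly one $U_\nu$, and
$\nu$ is orthogonal to all $e_i$. We set $k=n-1$, and choose linear
coordinates with $w_i=\langle Z,e_i\rangle$ for $1\le i\le m$, with
$w_0=\langle Z,\nu\rangle$, and with
\[
\langle Z,Z\rangle=\sum_{i=1}^k|w_i|^2+2\re(w_n\bar w_0).
\]

In both types $m\le k$, and $z_i=w_i/w_0$, $1\le i\le n$, are
holomorphic coordinates on $\B$. In Type II, only $\re z_n$ varies
along a geodesic that ends at $[\nu]$.

\begin{lem}\label{lem: charts}
There are finitely many charts whose $\G$-translates cover $\B$, such
that those of Type I are relatively compact, and on those of Type II
the functions $z_1,\dots,z_{n-1}$, $\im z_n$ and $x_\nu$ are bounded.
\end{lem}
\begin{proof}
By local finiteness, every $q$ near $p$ has $I(q)\subset I(p)$, and
lies in $U_\nu$ only if $p$ does. So by Lemma~\ref{lem: orth} every
point has a relatively compact chart as a neighborhood. Finitely many
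of these cover $\{\lambda\ge1\}$ up to the action of $\G$. For each
cusp, finitely many charts of Type II cover the horosphere
$\{x_\nu=1\}$ up to its stabilizer. For each of them take the union of
the open rays to $[\nu]$ that issue from its points on the horosphere.
By \eqref{ray} this is again a chart, with the same coordinates.
\end{proof}

\section{Passing to the quotient}\label{sec: quotient}

Write $\ell_w=\log|\langle Z,w\rangle|^2=\log(Nx_w)$. On the open set
\[
\Omega=\{Z: N(Z)>0,\ [Z]\in\B^\circ,\ N(Z)\,\lambda([Z])>1\}
\]
we have $N>\frac12$ and $\ell_\nu>0$ for all $\nu\in\cP$. Define
\begin{equation}\label{F}
F(Z)=\langle Z,Z\rangle+\sum_{e\in\cE}\phi(\ell_e)
+\sum_{\nu\in\cP}\psi(\ell_\nu),\qquad Z\in\Omega .
\end{equation}
If $e\notin I([Z])$, then $Nx_e>\e N\lambda>\e$. If $[Z]\notin U_\nu$,
then $Nx_\nu>e^L$. So over a chart all terms of the sums vanish, except
those of $e_1,\dots,e_m$ and, in Type II, of $\nu$. In particular $F$
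is smooth. It is invariant under the preimage of $\G$ in $U(n,1)$.

Over a chart we write $\ell_i=\log|w_i|^2$ and $\alpha_i=dw_i/w_i$ for
$0\le i\le m$. We abbreviate $h_i=h(\ell_i)$,
$\kappa_i=\kappa(\ell_i)$, $\phi_i=\phi(\ell_i)$ for $1\le i\le m$, and
$r=|w_0|^2$. The functions $\psi$, $u$, $v$ are evaluated at $\ell_0$
in Type II, and are replaced by the constants $0$, $1$, $1$ in Type I.

Let $\hat g$ be the complex Hessian of $F$. Over a chart,
\begin{equation}\label{ghat}
\hat g=\sum_{i=1}^mh_i|\alpha_i|^2+\sum_{j=m+1}^k|dw_j|^2+
\begin{cases}
-|dw_0|^2&\text{in Type I},\\
2\re(dw_n\,d\bar w_0)+\psi''|\alpha_0|^2&\text{in Type II}.
\end{cases}
\end{equation}
This is a product pseudo-K\"ahler metric of signature $(n,1)$. Let $E$
be the holomorphic Euler field, and set
\[
\mu=EF=-N+\sum\phi_i'+\psi',\qquad
\Delta=-\hat g(E,\bar E)=N-\sum\phi_i''-\psi''.
\]
By \eqref{small} we have $\Delta\ge\frac12-\delta>0$ on $\Omega$.

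\begin{lem}\label{lem: level}
Over each point of $\B^\circ$ there is exactly one circle of vectors
$Z\in\Omega$ with $\mu(Z)=-1$.
\end{lem}
\begin{proof}
On the fiber, $\mu$ is a function of $N\in(1/\lambda,\infty)$, and
$N\,d\mu/dN=-\Delta<0$. It tends to $-\infty$ as $N\to\infty$. Let $N$
decrease to $1/\lambda$. If $\lambda=2$, then
$\liminf\mu\ge-\frac12-\delta>-1$. If $\lambda=x_\nu<2$, then
$\ell_\nu\to0$, so $\psi'$ and $\mu$ tend to $+\infty$.
\end{proof}

We identify $\B^\circ$ with the quotient of $\{\mu=-1\}$ by the unit
scalars, and regard $N$, $\Delta$, $r$ and the $\ell_w$ as smooth
functions on it. The equation $\mu=-1$, together with \eqref{psi} and
\eqref{small}, gives
\begin{equation}\label{Delta}
N=1+\sum\phi_i'+\psi',\qquad
\Delta=u+\sum(\phi_i'-\phi_i''),\qquad u-\delta\le\Delta\le u .
\end{equation}

Call a $(1,0)$-vector at a point of $\{\mu=-1\}$ \emph{horizontal} if
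it is $\hat g$-orthogonal to $E$. Since
$\partial\mu=\hat g(\cdot,\bar E)$, such vectors are tangent to the
level set. Let $g$ be the Hermitian form on $\B^\circ$ obtained by
evaluating $\hat g$ on horizontal lifts.

To compute $g$ in a chart, set
\[
\sigma_i=\sqrt{h_i}\,\frac{dz_i}{z_i}\quad(1\le i\le m),\qquad
\sigma_j=\sqrt r\,dz_j\quad(m<j\le k),
\]
and define a $(1,0)$-form $a$ by
\begin{equation}\label{a}
\Delta a=\sum_{i=1}^m\sqrt{h_i}\,\sigma_i
+\sqrt r\sum_{j=m+1}^k\bar z_j\sigma_j+
\begin{cases}0&\text{in Type I},\\ r\,dz_n&\text{in Type II}.\end{cases}
\end{equation}
Given a $(1,0)$-vector on $\B^\circ$, let $X$ be its lift with
$dw_0(X)=0$. By \eqref{ghat}, $\hat g(X,\bar X)=\sum|\sigma_i|^2$ and
$\hat g(X,\bar E)=\Delta a$, where the forms are evaluated on the given
vector. So the horizontal lift is $X+aE$. It follows that
\begin{equation}\label{g}
g=\Delta|a|^2+\sum_{i=1}^k|\sigma_i|^2,
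\end{equation}
and that on horizontal vectors
\begin{equation}\label{alpha}
\partial\ell_0=\alpha_0=a,\qquad
\partial\ell_i=\alpha_i=a+\sigma_i/\sqrt{h_i}\quad(1\le i\le m).
\end{equation}
The forms $a,\sigma_1,\dots,\sigma_k$ span the cotangent space, so $g$
is positive definite. It is $\G$-invariant, and it is K\"ahler by
Lemma~\ref{lem: reduction}.

On the set where all $x_e>\e$ and all $x_\nu>e^L$, the solution in
Lemma~\ref{lem: level} is $N=1$, and $F=\langle Z,Z\rangle$ nearby.
Hence $g=g_0$ there. This set contains any given compact subset of
$\B^\circ$ if the $\nu$ are scaled up enough and $\e$ is small. This
proves the last assertion of Theorem~\ref{main}.

\section{Curvature is negative}\label{sec: curvature}

Let $\Theta$ be the complex Hessian of $\mu$ restricted to horizontal
vectors, and let $\hat Q$ be the curvature form of $\hat g$.
Lemma~\ref{lem: reduction} says that for horizontal $\xi$
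\begin{equation}\label{Q}
Q(\xi)=\hat Q(\xi)+\frac{q(\xi)}{\Delta},\qquad
q(\xi)=(\tr\Theta\xi)^2+\tr\big((\Theta\xi)^2\big).
\end{equation}

\begin{lem}\label{lem: theta}
In a chart,
\[
\Theta=D|a|^2+\sum_{i=1}^m\kappa_i
\Big|\sigma_i-\frac{1-\kappa_i}{\kappa_i}\sqrt{h_i}\,a\Big|^2
+\sum_{j=m+1}^k|\sigma_j|^2,
\]
where $D\ge(1-\delta)(u-u')$. In particular, $\Theta$ is positive
definite.
\end{lem}
\begin{proof}
The complex Hessians of $\mu$ and $F$ differ by
\[
\sum_{i=1}^m(\phi_i'''-\phi_i'')|\alpha_i|^2
+(\psi'''-\psi'')|\alpha_0|^2 .
\]
Here $\phi'''-\phi''=-(1-\kappa)h$, and $\psi'''-\psi''=-u'$ by
\eqref{psi}. So \eqref{g} and \eqref{alpha} give
\[
\Theta=(\Delta-u')|a|^2+\sum_{i=1}^k|\sigma_i|^2
-\sum_{i=1}^m(1-\kappa_i)\big|\sigma_i+\sqrt{h_i}\,a\big|^2 .
\]
Completing the square in each $\sigma_i$ yields the stated formula with
\[
D=\Delta-u'-\sum_{i=1}^m\frac{(1-\kappa_i)h_i}{\kappa_i}.
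\]
By \eqref{Delta} and \eqref{small}, $D\ge u-u'-\delta$. Finally,
$u-u'\ge1$.
\end{proof}

\begin{lem}\label{lem: Qhat}
Over a chart,
$\displaystyle\hat Q(\xi)=\sum_{i=1}^m\kappa_i'h_i\,\xi(\alpha_i)^2
-(u''-u')\,\xi(\alpha_0)^2$.
\end{lem}
\begin{proof}
We treat the factors of the product \eqref{ghat} one at a time. In the
coordinate $\log w_i$, the factor $h_i|\alpha_i|^2$ has curvature
component $-h''+h'^2/h=-\kappa'h$.

The only other factor that need not be flat is the last one in Type II.
In the coordinates $w_0,w_n$ its only nonconstant coefficient is
$\hat g_{0\bar0}=\psi''e^{-\ell_0}$, and the inverse matrix has
$\hat g^{0\bar0}=0$. So its only nonzero curvature component is
\[
\hat R_{0\bar00\bar0}=-e^{-\ell_0}\big(\psi''e^{-\ell_0}\big)''
=-e^{-2\ell_0}\big(\psi''''-2\psi'''+\psi''\big)
=e^{-2\ell_0}(u''-u'),
\]
where the last step uses \eqref{psi}. Since
$\xi^{0\bar0}=e^{\ell_0}\xi(\alpha_0)$, the lemma follows.
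\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $\xi\ne0$. By Lemma~\ref{lem: theta}, $q(\xi)>0$. Also
$\kappa'\ge0$. In Type I we therefore have $\hat Q\ge0$, and \eqref{Q}
gives $Q(\xi)>0$.

In Type II, Lemma~\ref{lem: theta} writes $\Theta$ as the sum of the
squared moduli of exactly $n$ forms, the first being $\sqrt D\,a$. In
this coframe $\xi$ is a Hermitian $n\times n$ matrix with first
diagonal entry $y=D\,\xi(a)$. Let $T$ be the sum of the other diagonal
entries. Then
\[
q(\xi)\ge(y+T)^2+y^2+\frac{T^2}{n-1}\ge\Big(1+\frac1n\Big)y^2 .
\]
Using Lemma~\ref{lem: u}, then $\Delta\le u$ and the lower bound on
$D$, we get
\[
(u''-u')\,\xi(a)^2
\le\Big(1+\frac1{2n}\Big)\frac{(u-u')^2}{u}\,\xi(a)^2
\le\frac{1+\frac1{2n}}{(1+\frac1n)(1-\delta)^2}\cdot
\frac{q(\xi)}{\Delta}.
\]
By \eqref{delta} the right hand side is less than $q(\xi)/\Delta$. Now
\eqref{Q} and Lemma~\ref{lem: Qhat} give $Q(\xi)>0$.
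\end{proof}

\section{Structure at infinity}\label{sec: ends}

From now on $\e$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
By \eqref{Delta}, \eqref{g} and \eqref{alpha},
\[
|d\ell_\nu|_g\le C\,u(\ell_\nu)^{-1/2}\ \text{ where }\ell_\nu\le L,
\qquad
|d\ell_e|_g\le C\,h(\ell_e)^{-1/2}\ \text{ where }\ell_e\le\log\e,
\]
with $C$ independent of $\nu$ and $e$. The integrals of $\sqrt u$ at
$0$ and of $\sqrt h$ at $-\infty$ diverge. At any one point only
finitely many $\nu$ and $e$ satisfy $\ell_\nu\le L$ or
$\ell_e\le\log\e$. Hence along a curve of finite length all $\ell_\nu$
have a common positive lower bound, and all $\ell_e$ have a common
lower bound.

By \eqref{Delta}, $N$ is then bounded along the curve. So the curve
stays in a set of the form
\[
\{x_w\ge c\ \text{ for all }w\in\cE\cup\cP\},\qquad c>0.
\]
This set is closed in $\B$, lies in $\B^\circ$, and is cocompact under
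$\G$. On it $g$ is bounded below by a multiple of $g_0$. Therefore the
curve converges to a point of $\B^\circ$.
\end{proof}

For the remaining two assertions it suffices to consider one of the
finitely many charts of Lemma~\ref{lem: charts}. We first note that
$\ell_0$ is bounded on it. In Type I, \eqref{Delta} gives
$\frac12<N\le1$, and $r=N/(1-|z|^2)$. In Type II we have $\ell_0>0$;
if $\ell_0\ge L$, then $N\le1$ and so $\ell_0\le\log x_\nu$.
Consequently, for $1\le i\le m$ the function
$\ell_i=\ell_0+\log|z_i|^2$ is bounded above, and
\begin{equation}\label{hbound}
h_i\le\frac{C}{1+\log^2|z_i|}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Set $\rho=\prod_{i\le m}|z_i|^{-2}(1+\log^2|z_i|)^{-1}$. This function
is integrable on bounded subsets of $\C^k$. We estimate the density of
the volume form with respect to Lebesgue measure in $z_1,\dots,z_n$,
using \eqref{a}, \eqref{g} and \eqref{hbound}.

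In Type I the density is at most $C\rho$, so the chart has finite
volume. In Type II it is at most $C\rho\,r^2/\Delta$. With
$z_1,\dots,z_{n-1}$ and $\im z_n$ held fixed, \eqref{a} and
\eqref{alpha} give
\[
d\ell_0=2\re a=\frac{2r}{\Delta}\,d(\re z_n).
\]
So the integral of $r^2/\Delta$ with respect to $\re z_n$ equals
$\frac12\int e^{\ell_0}d\ell_0$, which is uniformly bounded. The other
coordinates range over a bounded set, and the volume is again finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(4)]
Choose $C$ so that $\ell_i\le C-1$ on the chart, and set
$y_i=1/(C-\ell_i)\in(0,1]$ for $1\le i\le m$. The map
\[
(\ell_0,\ y_1,\dots,y_m,\ z_{m+1},\dots,z_k)
\]
takes values in a compact box. We take $[0,1]$ as the range of each
$y_i$, and in Type II we take the range of $\ell_0$ inside
$[0,\infty)$. Let $\cR$ be the ring of pullbacks of smooth complex
valued functions on this box. Its elements are bounded.

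By the formula for $h$ near $-\infty$, the ring $\cR$ contains
$(\sqrt{h_i}/y_i)^{\pm1}$, $\kappa_i/y_i$, $\phi_i'$ and $\phi_i''$. It
also contains $r^{\pm1/2}$ and $v$. By \eqref{Delta},
\[
\Delta=v^{-2n}\Big(1+v^{2n}\sum(\phi_i'-\phi_i'')\Big),
\]
and by \eqref{small} the second factor is at least $\frac34$ on the
whole box. Hence $\Delta^{-1/2}\in\cR$ and $u'\Delta^{-3/2}\in\cR$.

Set $\sigma_0=\sqrt\Delta\,a$. In Type II the forms
$\sigma_0,\dots,\sigma_{n-1}$ are a unitary coframe. In Type I we use
the coframe $\sigma_1,\dots,\sigma_n$. There $\sigma_0$ is an
$\cR$-linear combination of the coframe by \eqref{a}, so by \eqref{g}
the matrix of $g$ and its inverse have entries in $\cR$. In both types
let $\cA$ be the $\cR$-span of the coframe and its conjugates.

By \eqref{alpha}, $\cA$ contains $d\ell_0$ and $y_i\,d\ell_i$. It also
contains $dz_j$ for $m<j\le k$. Since $dy_i=y_i^2d\ell_i$, we get
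$d\cR\subset\cA$. Next,
\[
d\sigma_i=\tfrac12\kappa_i\,d\ell_i\wedge\sigma_i\quad(1\le i\le m),
\qquad
d\sigma_j=\tfrac12\,d\ell_0\wedge\sigma_j\quad(m<j\le k),
\]
and these lie in $\cA\wedge\cA$.

In Type II write \eqref{a} as $\Delta a=\theta+r\,dz_n$. Here $\theta$
is an $\cR$-linear combination of $\sigma_1,\dots,\sigma_k$, so
$d\theta\in\cA\wedge\cA$. Also $d\log\Delta\in\cA$, because
$u'\Delta^{-1}d\ell_0=2u'\Delta^{-3/2}\re\sigma_0$. Therefore
\[
d\sigma_0=\big(d\ell_0-\tfrac12d\log\Delta\big)\wedge\sigma_0
+\Delta^{-1/2}\big(d\theta-d\ell_0\wedge\theta\big)\in\cA\wedge\cA .
\]

Thus the structure functions of the coframe lie in $\cR$, and $\cR$ is
closed under differentiation along the dual frame. By the Koszul
formula the connection coefficients lie in $\cR$. So do the components
of the curvature tensor and of all its covariant derivatives, which are
therefore bounded.
\end{proof}

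\section{On cubic surfaces and fundamental groups}\label{sec: cor}

\begin{proof}[Proof of Corollary~\ref{cubic}]
Let $\mathcal O$ be the ring of Eisenstein integers, and give
$\mathcal O^5$ the standard Hermitian form of signature $(4,1)$. Let
$\G$ be its projective unitary group, which is a lattice in $PU(4,1)$,
and let $\cH$ consist of the hyperplanes orthogonal to vectors of norm
$1$. According to~\cite{ACT1}, the period map is an isomorphism of
complex orbifolds from the moduli space of smooth cubic surfaces onto
$\B^\circ/\G$.

The arrangement is locally finite, and as noted in~\cite{All} it is
orthogonal: if two distinct hyperplanes $H_e$, $H_{e'}$ meet, then
$\langle e,e'\rangle$ is an element of $\mathcal O$ of modulus less
than $1$, hence is zero. Now apply Theorem~\ref{main} and rescale.
\end{proof}

The same argument works for the ring of integers of any imaginary
quadratic field and any $n\ge2$. So there are examples with crossings
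and with hyperplanes in the cusps in every dimension.

\begin{proof}[Proof of Corollary~\ref{top}]
The universal cover is a complete simply connected K\"ahler manifold of
nonpositive curvature. It is diffeomorphic to $\R^{2n}$ by the
Cartan--Hadamard theorem, and Stein by a theorem of Wu (see~\cite{GW}).

Farrell and Jones~\cite[Addendum 0.5]{FJ} proved the following. Let $W$
be a compact aspherical manifold of dimension $\ge5$ whose fundamental
group is that of a complete $A$-regular nonpositively curved manifold.
Then any homotopy equivalence from a compact manifold to $W$ that
restricts to a homeomorphism of the boundaries is homotopic rel
boundary to a homeomorphism. This is the Borel conjecture for
$\pi_1(W)$, and by Theorem~\ref{main} it applies when
$\pi_1(W)\cong\pi_1(M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nopinch}]
Fix $H\in\cH$. The intersection of $\cH$ with each chart of
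Lemma~\ref{lem: charts} has finite $g_0$-volume, so the stabilizer
$\G_H$ acts on $H$ with finite covolume. In particular $\G_H$ contains
a nonabelian free group.

Let $\Lambda$ be the orbifold fundamental group of $\B^\circ/\G$. Let
$H^\circ$ be the connected set obtained from $H$ by deleting the other
hyperplanes, and let $\gamma\in\Lambda$ be a meridian of $H$ at a point
$p\in H^\circ$. It has infinite order, since it winds once around $H$.
For $\beta\in\G_H$, a path in $H^\circ$ from $p$ to $\beta p$, pushed
off $H$, defines a lift of $\beta$ to $\Lambda$. As $\beta$ preserves
the normal orientation of $H$, this lift commutes with $\gamma$. So the
centralizer of $\gamma$ contains a nonabelian free group. The same is
true for a power of $\gamma$ in any finite index subgroup of $\Lambda$.

In a discrete isometry group of a simply connected complete manifold of
pinched negative curvature, the centralizer of an element of infinite
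order preserves a point or a pair of points at infinity. Such a group
is virtually nilpotent~\cite{Bow}, which gives a contradiction.
\end{proof}

\appendix
\section{Curvature of a timelike quotient}\label{app}

The description of a K\"ahler quotient by a Legendre transform is
classical~\cite{HKLR}, and so is the curvature formula below for
positive definite metrics. We include a proof because the sign of
$\hat g(E,\bar E)$ matters.

\begin{lem}\label{lem: reduction}
Let $F$ be a smooth real function on an open subset of $V\setminus\{0\}$,
with both invariant under unit scalars. Suppose that its complex
Hessian $\hat g$ has signature $(n,1)$, and that
$\Delta=-\hat g(E,\bar E)>0$. Set $\mu=EF$. Then the form $g$ induced
on the quotient of $\{\mu=-1\}$ by horizontal lifts is K\"ahler for the
complex structure of the projective space, and
\[
R_{i\bar jk\bar l}=\hat R_{i\bar jk\bar l}
-\frac{\Theta_{i\bar j}\Theta_{k\bar l}
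+\Theta_{i\bar l}\Theta_{k\bar j}}{\Delta}
\]
on horizontal vectors, where $\Theta$ is the complex Hessian of $\mu$.
\end{lem}
\begin{proof}
Take local holomorphic coordinates $\zeta^1,\dots,\zeta^n$ on the
projective space and a holomorphic section $S(\zeta)$ of
$V\setminus\{0\}$. Write $Z=e^{\zeta^0}S(\zeta)$, so that
$E=\partial/\partial\zeta^0$. Then $F$ is a function of $\zeta$ and
$s=\zeta^0+\overline{\zeta^0}$. Set $f=F+s$. It has complex Hessian
$\hat g$, and satisfies $f_s=\mu+1$ and $f_{ss}=-\Delta$.

Let $s(\zeta)$ be the solution of $f_s=0$, and set
$P(\zeta)=f(s(\zeta),\zeta)$. Implicit differentiation gives
\[
P_{i\bar j}=f_{i\bar j}+f_{si}f_{s\bar j}/\Delta ,
\]
which is $\hat g$ evaluated on the horizontal lifts. So $P$ is a
K\"ahler potential for $g$.

Fix a point $\zeta=0$, and choose the coordinates so that
$P_{ik\bar j}(0)=0$. Multiplying $S$ by the exponential of a
holomorphic polynomial, we may assume that
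$s(\zeta)=s_{i\bar j}\zeta^i\overline{\zeta^j}+O(|\zeta|^3)$. From
$f_s(s(\zeta),\zeta)=0$ we get, at the origin,
\[
f_{si}=0,\qquad f_{sik}=0,\qquad
\Theta_{i\bar j}=f_{si\bar j}=\Delta\,s_{i\bar j}.
\]
In particular the vectors $\partial/\partial\zeta^i$, $1\le i\le n$,
are horizontal there. Expanding $f$ in $s$ about $s(\zeta)$ gives
\[
P(\zeta)=f(0,\zeta)
+\frac1{2\Delta}\big(\Theta_{i\bar j}\zeta^i\overline{\zeta^j}\big)^2
+O(|\zeta|^5),
\]
with $\Delta$ and $\Theta$ evaluated at the origin. Hence
$f_{ik\bar j}=0$ there as well. The terms quadratic in third
derivatives thus drop out of both curvature tensors, and
\[
R_{i\bar jk\bar l}=-P_{i\bar jk\bar l},\qquad
\hat R_{i\bar jk\bar l}=-f_{i\bar jk\bar l}.
\]
Differentiating the expansion of $P$ four times proves the formula.
\end{proof}

\begin{thebibliography}{HKLR}

\bibitem[AS]{AS} U.~Abresch and V.~Schroeder,
\emph{Graph manifolds, ends of negatively curved spaces and the
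hyperbolic 120-cell space}, J. Differential Geom. \textbf{35} (1992),
299--336.

\bibitem[All]{All} D.~Allcock,
\emph{Asphericity of moduli spaces via curvature},
J. Differential Geom. \textbf{55} (2000), 441--451.

\bibitem[ACT1]{ACT1} D.~Allcock, J.~A.~Carlson, and D.~Toledo,
\emph{The complex hyperbolic geometry of the moduli space of cubic
surfaces}, J. Algebraic Geom. \textbf{11} (2002), 659--724.

\bibitem[ACT2]{ACT2} D.~Allcock, J.~A.~Carlson, and D.~Toledo,
\emph{Orthogonal complex hyperbolic arrangements},
Contemp. Math. \textbf{312} (2002), 1--8.

\bibitem[Bel]{Bel} I.~Belegradek,
\emph{Complex hyperbolic hyperplane complements},
Math. Ann. \textbf{353} (2012), 545--579.

\bibitem[BH]{BH} I.~Belegradek and G.~C.~Hruska,
\emph{Hyperplane arrangements in negatively curved manifolds and
relative hyperbolicity}, Groups Geom. Dyn. \textbf{7} (2013), 13--38.

\bibitem[Bow]{Bow} B.~H.~Bowditch,
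\emph{Discrete parabolic groups},
J. Differential Geom. \textbf{38} (1993), 559--583.

\bibitem[FJ]{FJ} F.~T.~Farrell and L.~E.~Jones,
\emph{Rigidity for aspherical manifolds with $\pi_1\subset GL_m(\R)$},
Asian J. Math. \textbf{2} (1998), 215--262.

\bibitem[Fuj]{Fuj} K.~Fujiwara,
\emph{A construction of negatively curved manifolds},
Proc. Japan Acad. Ser. A \textbf{64} (1988), 352--355.

\bibitem[GR]{GR} H.~Garland and M.~S.~Raghunathan,
\emph{Fundamental domains for lattices in $\R$-rank 1 semisimple Lie
groups}, Ann. of Math. \textbf{92} (1970), 279--326.

\bibitem[GW]{GW} R.~E.~Greene and H.~Wu,
\emph{Function theory on manifolds which possess a pole},
Lecture Notes in Math. 699, Springer, 1979.

\bibitem[GH]{GH} H.~Guenancia and U.~Hamenst\"adt,
\emph{K\"ahler--Einstein metrics of negative curvature},
arXiv:2503.02838.

\bibitem[HKLR]{HKLR} N.~J.~Hitchin, A.~Karlhede, U.~Lindstr\"om, and
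M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry},
Comm. Math. Phys. \textbf{108} (1987), 535--589.

\bibitem[HS]{HS} C.~Hummel and V.~Schroeder,
\emph{Cusp closing in rank one symmetric spaces},
Invent. Math. \textbf{123} (1996), 283--307.

\bibitem[MS]{MS} G.~D.~Mostow and Y.-T.~Siu,
\emph{A compact K\"ahler surface of negative curvature not covered by
the ball}, Ann. of Math. \textbf{112} (1980), 321--360.

\bibitem[Siu]{Siu} Y.-T.~Siu,
\emph{The complex-analyticity of harmonic maps and the strong rigidity
of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980),
73--111.

\bibitem[SY]{SY} Y.-T.~Siu and S.-T.~Yau,
\emph{Compactification of negatively curved complete K\"ahler manifolds
of finite volume}, Seminar on Differential Geometry,
Ann. of Math. Stud. 102, Princeton Univ. Press, 1982, 363--380.

\bibitem[Zh]{Zh} F.~Zheng,
\emph{Examples of non-positively curved K\"ahler manifolds},
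Comm. Anal. Geom. \textbf{4} (1996), 129--160.

\end{thebibliography}

\end{document}
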